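\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sel}{\mathsf S}
\newcommand{\Quar}{\mathsf Q}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{Dimension-Free Robust Estimation of Gaussians\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

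\begin{document}
\maketitle

\begin{abstract}
We study estimation of the mean and covariance of an anisotropic Gaussian from $n$ samples, an $\eps$-fraction of which are replaced by an adversary. The optimal error depends on the covariance $\Sigma$ only through its trace and operator norm, but the estimators known to attain it take exponential time. When $\Sigma$ is unknown, earlier efficient estimators either have error of order $\sqrt\eps$ or need a sample size that grows with the ambient dimension.

We give polynomial-time estimators with dimension-free error and show that the cost of efficiency is governed by a third quantity, the Frobenius norm. Up to logarithmic factors, our error is the statistical optimum plus $\eps^{1/2}\|\Sigma\|_F\,n^{-1/4}$ for the covariance, and plus $\eps^{3/4}\|\Sigma\|_F^{1/2}n^{-1/8}$ for the mean. Once the Frobenius norm is restricted to the top $\sqrt n/\eps$ eigenvalues, we prove a matching lower bound against low-degree polynomials at \emph{every} covariance matrix. In particular, efficiency costs only logarithmic factors whenever $\|\Sigma\|_F^4\lesssim\|\Sigma\|^3\tr\Sigma$.

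The algorithm solves a short sequence of convex programs, each of which applies a separate moment test at every scale of the spectrum. Its only input besides the data is $\eps$.
\end{abstract}

\tableofcontents

\section{Introduction}

High-dimensional data are rarely isotropic. Much of the variance often lies in a few directions, followed by a long tail of small eigenvalues. The sample mean and sample covariance take advantage of this: their errors depend on the \emph{effective rank} $r=\tr\Sigma/\|\Sigma\|$, which can be far smaller than the dimension $d$.

The same is possible in the presence of outliers. Minasyan and Zhivotovskiy~\cite{MZ25} showed that, with $\|\Sigma\|=1$, both parameters of a Gaussian can be estimated to error $O(\sqrt{r/n}+\eps)$ from an $\eps$-corrupted sample, and that this is optimal. Their estimators take time exponential in $d$.

Efficient algorithms are known to get one of the two terms right. For the mean, Dalalyan and Minasyan~\cite{DM22} obtain a dimension-free bound in polynomial time, but its dependence on $\eps$ is $\sqrt\eps$ when $\Sigma$ is unknown. Moment-based algorithms~\cite{DKK16,KMZ22,ABMT25} reach error $\widetilde O(\eps)$, but use at least $d^2$ samples. For nearly isotropic data there is evidence that a quadratic cost is inherent~\cite{DKS17,DHPT24}. For a general spectrum it has not been known what should take the place of $d$. We ask:

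\begin{quote}
\centering
\emph{What dimension-free error can be achieved in polynomial time, and for which covariances does it match the statistical optimum?}
\end{quote}

\subsection{Our Results}

We answer both questions up to logarithmic factors, with hardness measured in the low-degree model. We allow the following adversary.

\begin{definition}[Strong Contamination]
Points $x_1,\dots,x_n$ are an \emph{$\eps$-corruption} of $x_1^*,\dots,x_n^*$ if $x_i\ne x_i^*$ for at most $\eps n$ indices. These indices, and the new values, may depend on the whole clean sample.
\end{definition}

Throughout, $k=\eps n$ is a positive integer, and our algorithms assume that $\eps$ is below a small absolute constant. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\Sigma$, with $\lambda_j=0$ for $j>d$. For a failure probability $\beta$, put
\[
\Lambda=\|\Sigma\|,\qquad
\rho=\sqrt{\frac{\tr\Sigma+\Lambda\log(2/\beta)}{n}},\qquad
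F^2=\sum_{j\le\lceil\sqrt n/\eps\rceil}\lambda_j^2,\qquad
\Phi=\frac{\sqrt\eps\,F}{n^{1/4}} .
\]
Here $\rho$ is the error of the sample mean on clean data, and $F\le\|\Sigma\|_F$. The quantity $\Phi$ will be the cost of efficiency.

\begin{theorem}[Dimension-Free Covariance Estimation]\label{thm:cov}
There is an $(nd)^{O(1)}$-time algorithm that, given $\eps$ and an $\eps$-corruption of $n$ independent samples from $\cN(\mu,\Sigma)$, outputs $\hS$ with the following property. For every $\beta\in(0,1)$, with probability at least $1-\beta$,
\[
\|\hS-\Sigma\|\ \lesssim\ \sqrt\Lambda\,\rho+\rho^2+\Lambda\,\eps\log(1/\eps)+\Phi\log^4 n .
\]
\end{theorem}

\begin{theorem}[Dimension-Free Mean Estimation]\label{thm:mean}
In the same setting, there is an $(nd)^{O(1)}$-time algorithm that outputs $\hat\mu$ such that, with probability at least $1-\beta$,
\[
|\hat\mu-\mu|\ \lesssim\ \rho+\sqrt\Lambda\,\eps\sqrt{\log(1/\eps)}+\sqrt{\eps\Phi}\,\log^2 n .
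\]
\end{theorem}

Let $s=\|\Sigma\|_F^2/\|\Sigma\|^2\le r$ be the \emph{stable rank}. By the two theorems, $n=\widetilde O((r+s^2+\log(1/\beta))/\eps^2)$ samples suffice for errors $O(\Lambda\eps\log(1/\eps))$ and $O(\sqrt\Lambda\,\eps\sqrt{\log(1/\eps)})$. So the quadratic cost is paid in the stable rank, not in the dimension or the effective rank. Table~\ref{tab:compare} compares this with earlier work.

The last term in each theorem is needed at every $\Sigma$, in the following sense.

\begin{theorem}[Low-Degree Lower Bound]\label{thm:lb}
Fix any $\Sigma\ne0$, a degree $D\ge1$, and $n^{-1/2}\le\eps\le1/2$. There is a random pair $(\mu',\Sigma')$ that always satisfies
\[
\tfrac12\Sigma\preceq\Sigma'\preceq\Sigma,\qquad
\|\Sigma'-\Sigma\|\gtrsim\frac{\Phi}{(D\log n)^{1/2}},\qquad
|\mu'|\gtrsim\frac{\sqrt{\eps\Phi}}{(D\log n)^{1/4}},
\]
together with a mixture $(1-\eps')\cN(\mu',\Sigma')+\eps'\mathcal D$, where $\eps'\le\eps/2$, for which the following holds. Let $\mathbb P_1$ be the law of $n$ samples from this random mixture, and let $\mathbb P_0=\cN(0,\Sigma)^{\otimes n}$. Every polynomial $p$ of degree at most $D$ satisfies
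$|\E_{\mathbb P_1}p-\E_{\mathbb P_0}p|\le0.1\sqrt{\Var_{\mathbb P_0}p}$.
\end{theorem}

\begin{remark}[On Optimality]
A sample from $\mathbb P_1$ is an $\eps$-corrupted Gaussian sample except with probability $e^{-\eps n/6}$. An estimator whose error is below half of either separation would therefore distinguish $\mathbb P_1$ from $\mathbb P_0$. Theorem~\ref{thm:lb} with $D=\operatorname{polylog}n$ is the standard evidence that no efficient algorithm does so~\cite{KWB19}; it is not a proof of hardness for all algorithms. When $\eps<n^{-1/2}$, the quantities $\Phi$ and $\sqrt{\eps\Phi}$ are dominated by the other terms in our bounds. For $\rho^2\le\Lambda$, those other terms are statistically optimal~\cite{CGR18,MZ25} apart from their logarithms in $1/\eps$, and these logarithms cannot be removed by efficient statistical query algorithms~\cite{DKS17}. We have not optimized the powers of $\log n$.
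\end{remark}

\begin{table}[h]
\centering\small
\begin{tabular}{llll}
\toprule
Paper & Error for the mean & Condition on $n$ & Time\\
\midrule
\cite{MZ25} & $\sqrt{r/n}+\eps$ & none & exponential\\
\cite{DKP20,DM22} & $\sqrt{r/n}+\sqrt\eps$ & none & polynomial\\
\cite{DKK16,KMZ22,ABMT25} & $\eps$ & $n\gtrsim d^2/\eps^2$ at best & polynomial\\
\cite{DHPT24} & $\eps^{1/2+\Omega(\delta)}$ & $n\gtrsim\eps^{2-\delta}d^{2+2\alpha}+d^{1+\alpha}$ & $n^{O(1/\alpha)}$\\
Theorem~\ref{thm:mean} & $\sqrt{r/n}+\eps+\eps^{3/4}(s^2/n)^{1/8}$ & none & polynomial\\
\bottomrule
\end{tabular}
\caption{Robust mean estimation with unknown covariance and $\|\Sigma\|=1$. Logarithmic factors are suppressed.}\label{tab:compare}
\end{table}

\subsection{Application: When Efficiency Is Free}

The theorems identify the spectra that have a computational gap. Define
\[
\Gamma(\Sigma)=\frac{\|\Sigma\|_F^4}{\|\Sigma\|^3\tr\Sigma}=\frac{s^2}{r}.
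\]

\begin{corollary}\label{cor:gap}
If $\Gamma(\Sigma)=O(1)$, then for all $n\ge r$ and all admissible $\eps$ our estimators attain the rates of \cite{MZ25} up to logarithmic factors. Conversely, for every $\Sigma$ there are $n$ and $\eps$ at which the separations in Theorem~\ref{thm:lb} exceed those rates by factors $\Gamma^{1/4}$ for the covariance and $\Gamma^{1/8}$ for the mean, up to powers of $D\log n$.
\end{corollary}

\begin{proof}
Normalize $\Lambda=1$. We have $\Phi^2\le\sqrt\Gamma\cdot\eps\sqrt{r/n}$. If $\Gamma=O(1)$, both $\Phi$ and $\sqrt{\eps\Phi}$ are thus $O(\eps+\sqrt{r/n})$. For the converse take $\eps\le r^{-3/4}$ and $n=\lceil r/\eps^2\rceil$, so that the statistical rate is $\Theta(\eps)$ and $\sqrt n/\eps\ge r^2$. Since $\lambda_j\le r/j$, the eigenvalues omitted from $F$ have squared sum at most $1\le F^2$. Hence $\Phi\asymp\eps\,\Gamma^{1/4}$.
\end{proof}

For a power law $\lambda_j=j^{-a}$, $j\le d$, we get $\Gamma\asymp d^{1-3a}$ when $a<1/3$ and $\Gamma=O(1)$ when $a\ge1/3$. The gap closes exactly at exponent $1/3$. At that exponent we reach error $\widetilde O(\eps)$ from $\widetilde O(d^{2/3}/\eps^2)$ samples, where earlier efficient guarantees required $d^2/\eps^2$.

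\section{Technical Overview}

Take $\mu=0$ and $\Lambda=1$. It is enough to shrink about $\eps n$ of the points so that what remains of the outliers has small \emph{energy} $\frac1n\sum_{i\text{ corrupted}}\ip{x_i,v}^2$ in every direction $v$. There are two known ways to control this energy, and neither is enough for an anisotropic Gaussian.

\paragraph{Matching the fourth moment.}
Suppose that the reweighted data have certified kurtosis at most $3+\kappa$. In any one direction, the inliers already supply nearly all of the $3$. This leaves a fourth moment of about $\kappa+\eps$ for the outliers, so their energy is about $\sqrt{\eps\kappa}+\eps$ by Cauchy--Schwarz. The lower bound on the inliers needs no certificate, because it is used only in the analysis, for one direction and for the points that the program itself selected. This principle is due to Kothari, Manohar and Zhang~\cite{KMZ22} and to Anderson, Bakshi, Majid and Tiegel~\cite{ABMT25}. In $m$ dimensions one can certify $\kappa\approx m/\sqrt n$, but only when $m\lesssim\sqrt n$.

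\paragraph{Bounding sparse singular values.}
One can instead certify that \emph{every} set of $\eps n$ points has small energy, as Diakonikolas, Hopkins, Pensia and Tiegel do~\cite{DHPT24}. This works for $m\gg\sqrt n$, but the bound obtained never falls below $\sqrt\eps$.

\paragraph{One test for each scale.}
Consider $m$ eigenvalues of size about $\lambda$. Where they apply, both methods cost $\lambda\sqrt{\eps m}\,n^{-1/4}$, and $\lambda\sqrt m\le\|\Sigma\|_F$. This is the source of the Frobenius norm. To aim for error $\gamma$, we use the second method on all eigenvalues below roughly $\gamma/\sqrt\eps$, where a relative error of $\sqrt\eps$ is affordable. If $\gamma\gg\Phi$, fewer than $\sqrt n$ eigenvalues remain. We apply the first method to these, separately on each dyadic scale.

\paragraph{The adversary chooses the subspaces.}
The eigenspaces must be read off from an earlier estimate, which the adversary influences. By tilting them toward the tail of the spectrum, it can make the projected \emph{inliers} depend on many more than $\sqrt n$ coordinates, and the fourth-moment certificate then no longer applies to them. Sample splitting does not help, since the outliers in one half may depend on the inliers in the other.

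We therefore allow the program to move the projected points by a matrix $\Delta$ of small operator norm. This keeps the program convex, and it lets the inliers discard whatever has leaked in from lower scales. At scale $\lambda$ the leak has relative size $\gamma/\lambda$. Allowing $\Delta$ then costs $\gamma/\lambda$ in kurtosis, which is the uncertainty already present in the variance. As a result, one convex program turns error $\gamma$ into error $\gamma/2$, and we iterate.

\section{Related Work}

\paragraph{Dimension-free robust estimation.}
Lugosi and Mendelson~\cite{LM21} and Abdalla and Zhivotovskiy~\cite{AZ22} gave trimmed estimators of the mean and covariance with dimension-free error. The optimal Gaussian rates are from \cite{MZ25}, and Hammami~\cite{Ham26} recently studied the anisotropic problem under constraints on the mean. For known $\Sigma$, \cite{DM22} attains $\rho+\sqrt\Lambda\,\eps\sqrt{\log(1/\eps)}$ in polynomial time. Section~\ref{sec:mean} runs their iteration with an estimate in place of $\Sigma$.

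\paragraph{Efficient estimation with unknown covariance.}
The first efficient algorithms are those of \cite{DKK16,LRV16}. Fourth-moment certificates go back to \cite{BBH12}. The closest work on subquadratic sample sizes is \cite{DHPT24}; see also \cite{DHK25}. Its guarantees depend on $d$. Our Lemma~\ref{lem:iso} is a version of its isotropic certificate, which we prove directly because we need a single semidefinite program with only logarithmic loss. That proof uses the familiar device of rearranging a matrix by the symmetries of a pseudo-moment, as in \cite{HSS15}. Combining outliers with small displacements of all points has been studied as a corruption model~\cite{NGS24,PP25}; here the displacement is a variable of the program.

\paragraph{Lower bounds.}
Hiding a moment-matching distribution in a random direction is the method of \cite{DKS17}. Related instances near the identity covariance appear in \cite{MW21,DKKPP22,DHPT24}. We place such an instance in the best leading eigenspace of $\Sigma$.

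\section{Preliminaries}

\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|z\|_p=(\frac1n\sum_i|z_i|^p)^{1/p}$ for $z\in\R^n$. The symbols $C$ and $\lesssim$ hide absolute constants. Put $\ell=\log n$, $m_*=\lceil\sqrt n/\eps\rceil$ and $\sigma(u)=\sqrt{u^\top\Sigma u}$. Since $n\ge1/\eps$, we may assume that $n$ is large.

The matrix $X$ has rows $x_i$, and $X^*$ has rows $x_i^*-\mu$. The set of corrupted indices is $B$, and $Y_B$ consists of the rows of $Y$ in $B$. In the analysis we use the eigenbasis of $\Sigma$, so that column $j$ of $X^*$ is $\sqrt{\lambda_j}$ times column $j$ of a standard Gaussian matrix $G$. We give $G$ as many columns as needed, and write $G_{[m]}$ for the first $m$ of them.

\subsection{Concentration Bounds}

The following properties of the clean sample are never certified. They are proved in Appendix~\ref{app:res}.

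\begin{lemma}[Resilience]\label{lem:res}
With probability at least $1-\beta/2$, the following hold for all $u\in\R^d$, where $t=X^*u$.
\begin{itemize}
\item[(R1)] $\big|\|t\|_2-\sigma(u)\big|\lesssim\rho|u|$ and $|\frac1n\sum_it_i|\lesssim\rho|u|$. In particular, $\|\frac1nX^{*\top}X^*-\Sigma\|\lesssim\sqrt\Lambda\rho+\rho^2$.
\item[(R2)] If $a\in[0,1]^n$ and $\sum_ia_i\le4k$, then $\frac1n\sum_ia_it_i^2\lesssim\sigma(u)^2\eps\log(1/\eps)+\rho^2|u|^2$.
\item[(R3)] If $\omega\in[0,1]^n$, $\sum_i(1-\omega_i)\le2k$ and $\delta\in\R^n$, then
\[
\big\|(\omega_it_i-\delta_i)_i\big\|_4\ \ge\ 3^{1/4}\sigma(u)-C\big(\sigma(u)\,\eps\log^2(1/\eps)+\rho|u|+\|\delta\|_2\big).
\]
\end{itemize}
\end{lemma}

\subsection{Two Semidefinite Relaxations}

\begin{definition}
Let $Y\in\R^{n\times m}$ have rows $y_i$.
\begin{enumerate}
\item $\Sel(Y)^2$ is the maximum of $\frac1n\sum_{i=1}^ny_i^\top Z_{ii}y_i$ over PSD block matrices $(Z_{ij})_{0\le i,j\le n}$ whose blocks are \emph{symmetric} $m\times m$ matrices satisfying
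\[
Z_{0i}=Z_{ii}\ \ (i\ge1),\qquad\sum_{i\ge1}Z_{ii}\preceq kZ_{00},\qquad\tr Z_{00}\le1 .
\]
\item $\Quar(Y)$ is the maximum of $\frac1n\sum_i\ip{T,y_i^{\otimes4}}$ over symmetric $4$-tensors $T$ whose $m^2\times m^2$ flattening is PSD with trace at most $1$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:basic}
$\Sel$ is a seminorm and $\Quar$ is convex. Neither increases when rows are set to zero. Moreover:
\begin{enumerate}
\item[(a)] $\|Y_I\|/\sqrt n\le\Sel(Y)\le\|Y\|/\sqrt n$ if $|I|\le k$, and $\|Yv\|_4^4\le\Quar(Y)$ if $|v|=1$.
\item[(b)] $\Sel(YA)\le\|A\|\,\Sel(Y)$ and $\Quar(YA)\le\|A\|^4\Quar(Y)$ for every matrix $A$.
\item[(c)] If the columns of $Y$ are split into groups $Y_1,\dots,Y_J$, then $\Sel(Y)^2\le\sum_j\Sel(Y_j)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every row contributes a nonnegative amount, and $\Sel$ is a maximum of seminorms. The second derivative of $\ip{T,y^{\otimes4}}$ in direction $h$ is $12(y\otimes h)^\top T(y\otimes h)\ge0$, so $\Quar$ is convex.

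For (a), take $Z_{ij}=z_iz_jvv^\top$, where $z$ is the indicator of $I\cup\{0\}$, and take $T=v^{\otimes4}$. The upper bound holds because $Z_{00}-Z_{ii}=Z_{00}-Z_{0i}-Z_{i0}+Z_{ii}\succeq0$. For (b), if $\|A\|\le1$ then $Z_{ij}\mapsto AZ_{ij}A^\top$ and $T\mapsto(A\otimes A)T(A\otimes A)^\top$ preserve feasibility. For (c), restrict a feasible $Z$ to group $j$ and let $\theta_j$ be the trace of the restricted $Z_{00}$. Then $\sum_j\theta_j\le1$, and the triangle inequality bounds the square root of the objective by $\sum_j\sqrt{\theta_j}\,\Sel(Y_j)$. Now apply Cauchy--Schwarz.
\end{proof}

Both functions are values of polynomial-size semidefinite programs, and a maximizer supplies a subgradient. Convex programs built from them can therefore be solved by the ellipsoid method. As usual, we treat eigendecompositions and convex programs as solved exactly. The moment and norm bounds below are met with room to spare, so small numerical errors are harmless.

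The clean sample admits the following certificates, proved in Appendix~\ref{app:cert}.

\begin{lemma}[Certificates]\label{lem:cert}
With probability at least $1-\beta/2$:
\begin{itemize}
\item[(C1)] For every orthogonal projection $P$, \ $\Sel(X^*P)^2\lesssim\sqrt\eps\,\|P\Sigma P\|+\rho^2+\ell^{3/2}\Phi$.
\item[(C2)] There is a matrix $G'$ with $\|G-G'\|\lesssim\sqrt{\log(2/\beta)}$ such that $\Quar(G'_{[m]})\le3+C\ell^3m/\sqrt n$ for all $m\le\sqrt n/2$.
\end{itemize}
\end{lemma}

\section{Robust Covariance Estimation}\label{sec:cov}

In this section we prove Theorem~\ref{thm:cov}. The points $(x_{2i}-x_{2i-1})/\sqrt2$ form a corruption of $\lfloor n/2\rfloor$ samples from $\cN(0,\Sigma)$ with at most $k$ outliers. Passing to them changes the claimed bound by at most a constant factor, so we assume $\mu=0$. We condition on Lemmas~\ref{lem:res} and~\ref{lem:cert}; the rest of the argument is deterministic. The target error is
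\[
b=\sqrt\Lambda\,\rho+\rho^2+\Lambda\,\eps\log(1/\eps)+\ell^4\Phi .
\]

\paragraph{The convex program.}
We use three absolute constants: a large $C_1$, a small $\theta\le1/6$, and a large $K$, chosen in this order. We assume $\eps\le\theta^4$. Given $\hS\succeq0$ and $\gamma>0$, set
\[
\tau_j=2^j\theta\gamma/\sqrt\eps\quad(j\ge0),\qquad\text{so that }\tau_0\ge\gamma/\theta .
\]
Let $P_0$ project onto the eigenvectors of $\hS$ with eigenvalue at most $\tau_0$. For $j\ge1$, let $P_j$ project onto those with eigenvalue in $(\tau_j/2,\tau_j]$, and put
\[
R_j=(\hS+\gamma I)^{-1/2}P_j,\qquad\kappa_j=\frac{\gamma^2}{\eps\,\ell^4\tau_j^2}.
\]
Call $j\ge1$ \emph{active} if $P_j\ne0$. The variables are $w\in\R^n$, with $W=\operatorname{diag}(w)$, and a matrix $\Delta_j\in\R^{n\times d}$ for each active $j$:
\[
\cA(\hS,\gamma)=\left\{
\begin{aligned}
&\text{(A1)}&&w\in[0,1]^n,\quad\textstyle\sum_i(1-w_i)\le k\\
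&\text{(A2)}&&\Sel(WXP_0)^2\le\gamma/10\\
&\text{(A3)}&&\|\Delta_j\|\le C_1\sqrt n\,\gamma/\tau_j&&\text{for active }j\\
&\text{(A4)}&&\Quar(WXR_j-\Delta_j)\le3+\kappa_j&&\text{for active }j
\end{aligned}\right\}.
\]
The arguments of $\Sel$ and $\Quar$ are linear in the variables, so the program is convex.

\begin{algorithm}[Dimension-Free Covariance Estimation]\label{alg:cov}\mbox{}
\begin{description}
\item[Input:] Points $x_1,\dots,x_n$ and the corruption rate $\eps$.
\item[Operations:]\mbox{}
\begin{enumerate}
\item Let $q$ be the $(k+1)$-st largest of the numbers $|x_i|^2$. If $q=0$, return $0$. Otherwise set $\hS_0=0$ and $\gamma_t=2q\cdot2^{-t}$.
\item For $t=0,1,\dots,\lceil3\log_2n\rceil$:
\begin{enumerate}
\item Solve $\cA(\hS_t,\gamma_t)$. If it is infeasible, return $\hS_t$.
\item Set $\hS_{t+1}=\frac1nX^\top W^2X$. If $\|\hS_{t+1}-\hS_t\|>2\gamma_t$, return $\hS_t$.
\end{enumerate}
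\item Return the last iterate.
\end{enumerate}
\end{description}
\end{algorithm}

The stopping rule is in the spirit of Lepski's method~\cite{Lep90}. It is the reason that the algorithm needs no information about $\Sigma$ or $\beta$. The analysis rests on one lemma.

\begin{lemma}[Halving the Error]\label{lem:main}
Suppose that $\hS\succeq0$, $\|\hS-\Sigma\|\le\gamma$ and $\gamma\ge Kb$. Then $\cA(\hS,\gamma)$ is feasible, and every feasible solution satisfies $\|\frac1nX^\top W^2X-\Sigma\|\le\gamma/2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
At most $2k$ indices are corrupted or have $|x_i|^2>q$. Applying (R1) and (R2) to a top eigenvector of $\Sigma$ gives $q\ge\Lambda-Cb$. This settles the case $q=0$. One of the $k+1$ longest points is uncorrupted, so also $q\le\|X^*\|^2\lesssim n(\Lambda+\rho^2)\lesssim n^2b$.

Let $t_*$ be the first index with $\gamma_{t_*}<Kb$. Then $t_*\le2\log_2n+1$. If $t_*=0$, then $\|\hS_0-\Sigma\|=\Lambda\le q+Cb\lesssim b$. Otherwise $\Lambda\le q+Cb\le\gamma_0$. By induction and Lemma~\ref{lem:main}, we then have $\|\hS_t-\Sigma\|\le\gamma_t$ for all $t\le t_*$, and neither stopping rule applies in a round $t<t_*$. In both cases $\|\hS_{t_*}-\Sigma\|\lesssim b$. The remaining rounds move the estimate by at most $\sum_{t\ge t_*}2\gamma_t\le4Kb$.
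\end{proof}

We now prove Lemma~\ref{lem:main}. No hidden constant below depends on $\theta$ or $K$. If $j$ is active, then $\tau_j/2<\|\hS\|\le\Lambda+\theta\tau_j$. Together with $\gamma\ge b$, this gives
\begin{equation}\label{eq:scales}
\gamma/\theta\le\tau_j\le3\Lambda,\qquad\rho^2\le\gamma,\qquad\rho\sqrt{\tau_j}\lesssim\gamma .
\end{equation}
Since $\gamma\ge\Lambda/n$, there are $O(\ell)$ active scales. Also, $\hS-\gamma I\preceq\Sigma\preceq\hS+\gamma I$ implies that every unit vector $v$ in the range of $P_j$ satisfies
\begin{equation}\label{eq:white}
|R_jv|^2\le2/\tau_j,\qquad1-4\gamma/\tau_j\le\sigma(R_jv)^2\le1 .
\end{equation}

\subsection{Feasibility}

Let $w$ be the indicator of the uncorrupted points. Then (A1) holds and $WX=WX^*$. Since $\|P_0\Sigma P_0\|\le2\tau_0$, property (C1) gives $\Sel(WXP_0)^2\lesssim\theta\gamma+b$. This is at most $\gamma/20$ for our choice of constants, which proves (A2).

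Fix an active $j$. Let $\Pi$ project onto the eigenvectors of the \emph{true} covariance with eigenvalue at least $\tau_j/4$, and let $m$ be its rank.

\paragraph{The rank is small.}
We have $\min(m,m_*)\,\tau_j^2/16\le F^2$. Moreover,
\[
\frac{16F^2}{\tau_j^2}=\frac{16\sqrt n\,\Phi^2}{\eps\tau_j^2}\le\frac{16\sqrt n\,\Phi^2}{\theta^2\gamma^2}\le\frac{\sqrt n}{2}<m_* .
\]
Hence $m\le16\sqrt n\,\Phi^2/(\eps\tau_j^2)\le\sqrt n/2$. By (C2) and $\gamma\ge K\ell^4\Phi$,
\begin{equation}\label{eq:kurt}
\Quar(G'_{[m]})\le3+\frac{C\ell^3\Phi^2}{\eps\tau_j^2}\le3+\frac{\kappa_j}2 .
\end{equation}

\paragraph{The leak is small.}
Let $E=(I-\Pi)P_j$. Then $E\hS=\Sigma E+(I-\Pi)(\hS-\Sigma)P_j$. The left side has norm at least $(\tau_j/2)\|E\|$, and $\|\Sigma E\|\le(\tau_j/4)\|E\|$. So $\|E\|\le4\gamma/\tau_j$. By (R1) and \eqref{eq:scales}, $\|X^*(I-\Pi)\|\lesssim\sqrt{n\tau_j}$. Using \eqref{eq:white},
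\begin{equation}\label{eq:leak}
\|X^*(I-\Pi)R_j\|\le\|X^*(I-\Pi)\|\,\|E\|\,\|R_j\|\lesssim\sqrt n\,\gamma/\tau_j .
\end{equation}

\paragraph{Choosing $\Delta_j$.}
Write $X^*\Pi R_j=G_{[m]}N$, where $N$ consists of the first $m$ rows of $\Sigma^{1/2}R_j$. By \eqref{eq:white}, $\|N\|\le1$. Set
\[
\Delta_j=W\big[(G_{[m]}-G'_{[m]})N+X^*(I-\Pi)R_j\big].
\]
Then $WXR_j-\Delta_j=WG'_{[m]}N$, so (A4) follows from \eqref{eq:kurt} and Lemma~\ref{lem:basic}. Finally,
\[
\|G-G'\|\lesssim\sqrt{\log(2/\beta)}\le\rho\sqrt{n/\Lambda}\le\sqrt n\,\gamma/\Lambda\le3\sqrt n\,\gamma/\tau_j .
\]
With \eqref{eq:leak}, this proves (A3) when $C_1$ is large enough.

\subsection{Every Feasible Solution Is Accurate}

Take any feasible solution. Let $\omega_i=w_i$ for $i\notin B$ and $\omega_i=0$ for $i\in B$, so that $\sum_i(1-\omega_i)\le2k$. Let $\mathcal E_j=\frac1n\|(WXP_j)_B\|^2$ be the energy of the outliers at scale $j$. By (A2) and Lemma~\ref{lem:basic}(a), $\mathcal E_0\le\gamma/10$.

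\paragraph{Bounding one scale.}
Fix an active $j$ and a unit vector $v$ in the range of $P_j$. Put $u=R_jv$ and $y=WXu-\Delta_jv$. By (A4), $\|y\|_4^4\le3+\kappa_j$.

Apply (R3) to $u$ and $\omega$, with $\delta$ equal to $\Delta_jv$ outside $B$ and to zero on $B$. By (A3), $\|\delta\|_2\lesssim\gamma/\tau_j$. By \eqref{eq:scales} and \eqref{eq:white}, both $\rho|u|$ and $1-\sigma(u)$ are also $O(\gamma/\tau_j)$. Since $(3^{1/4}-x)_+^4\ge3-10x$ for $x\ge0$, we get
\[
\frac1n\sum_{i\notin B}y_i^4\ \ge\ 3-C\big(\gamma/\tau_j+\eps\log^2(1/\eps)\big).
\]
Subtracting this from the upper bound and applying Cauchy--Schwarz,
\[
\frac1n\sum_{i\in B}y_i^2\le\sqrt\eps\,\Big(\frac1n\sum_{i\in B}y_i^4\Big)^{1/2}
\lesssim\sqrt{\eps\kappa_j}+\sqrt{\eps\gamma/\tau_j}+\eps\log(1/\eps).
\]
Adding back $\Delta_jv$ costs a factor of two and a term $O(\gamma^2/\tau_j^2)$. This bounds $\frac1n\|(WXR_j)_B\|^2$. Now $P_j=R_j(\hS+\gamma I)^{1/2}P_j$ and $\|(\hS+\gamma I)^{1/2}P_j\|^2\le2\tau_j$. Therefore
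\[
\mathcal E_j\ \lesssim\ \frac{\gamma}{\ell^2}+\sqrt{\eps\gamma\tau_j}+\tau_j\,\eps\log(1/\eps)+\frac{\gamma^2}{\tau_j}.
\]

\paragraph{Summing over scales.}
There are $O(\ell)$ active scales, and the last three terms are geometric in $j$. By \eqref{eq:scales},
\[
\sum_{j\ge1}\mathcal E_j\lesssim\frac\gamma\ell+\sqrt{\eps\gamma\Lambda}+\Lambda\eps\log(1/\eps)+\theta\gamma\lesssim\Big(\frac1\ell+\frac1{\sqrt K}+\theta\Big)\gamma .
\]
So this sum is at most $\gamma/10$. The $P_j$ are orthogonal projections that sum to the identity, hence $\frac1n\|(WX)_B\|^2\le\sum_{j\ge0}\mathcal E_j\le\gamma/5$. To finish, write
\[
\tfrac1nX^\top W^2X=\tfrac1nX^{*\top}X^*-\tfrac1n\sum_i(1-\omega_i^2)\,x_i^*x_i^{*\top}+\tfrac1n(WX)_B^\top(WX)_B .
\]
By (R1), the first term is within $O(b)$ of $\Sigma$. Since $\sum_i(1-\omega_i^2)\le4k$, the second has norm $O(b)$ by (R2). The total error is at most $\gamma/5+O(b)\le\gamma/2$. This proves Lemma~\ref{lem:main}.\qed

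\section{Robust Mean Estimation}\label{sec:mean}

We deduce Theorem~\ref{thm:mean} by running the reweighting iteration of \cite{DM22} with our covariance estimate.

\begin{algorithm}[Dimension-Free Mean Estimation]\mbox{}
\begin{description}
\item[Input:] Points $x_1,\dots,x_n$ and the corruption rate $\eps$.
\item[Operations:]\mbox{}
\begin{enumerate}
\item Compute $\hS$ as in Theorem~\ref{thm:cov}.
\item Let $\mu_0$ be the center of the smallest ball that is centered at a data point and contains $n-k$ data points.
\item For $t=0,\dots,\lceil\log_2n\rceil$, choose $w$ subject to (A1) to minimize
\[
\lambda_{\max}\Big(\tfrac1n\textstyle\sum_iw_i(x_i-\mu_t)(x_i-\mu_t)^\top-\hS\Big),
\]
and set $\mu_{t+1}=\sum_iw_ix_i/\sum_iw_i$. Return the last iterate.
\end{enumerate}
\end{description}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
With probability at least $1-\beta$, we have $\|\hS-\Sigma\|\lesssim b$ and Lemma~\ref{lem:res} holds for the points $\xi_i=x_i^*-\mu$. Let $a=\rho+\sqrt\Lambda\,\eps\sqrt{\log(1/\eps)}$, so that $a^2\lesssim b$, and let $h=\mu_t-\mu$. For every $\omega\in[0,1]^n$ with $\sum_i(1-\omega_i)\le2k$, properties (R1) and (R2) and Cauchy--Schwarz give
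\begin{equation}\label{eq:stable}
\Big|\frac1n\sum_i\omega_i\xi_i\Big|\lesssim a,\qquad
\Big\|\frac1n\sum_i\omega_i(\xi_i-h)(\xi_i-h)^\top-\hS\Big\|\lesssim b+|h|^2 .
\end{equation}
The indicator of the uncorrupted points is feasible in Step 3, so the minimum is at most $C(b+|h|^2)$. Apply \eqref{eq:stable} to the uncorrupted part of the minimizer $w$ and subtract. This leaves
\[
\Big\|\frac1n\sum_{i\in B}w_i(x_i-\mu_t)(x_i-\mu_t)^\top\Big\|\lesssim b+|h|^2 .
\]
Next, write
\[
\sum_iw_i(x_i-\mu)=\sum_{i\notin B}w_i\xi_i+\sum_{i\in B}w_i(x_i-\mu_t)+\sum_{i\in B}w_ih .
\]
We bound the first sum by \eqref{eq:stable} and the second by Cauchy--Schwarz. For small $\eps$ this gives
\[
|\mu_{t+1}-\mu|\le C\big(a+\sqrt{\eps b}+\sqrt\eps\,|h|\big)\le C\big(a+\sqrt{\eps b}\big)+\tfrac12|\mu_t-\mu| .
\]

Let $L=\max_i|\xi_i|$. By (R1), $L\lesssim\sqrt n(\sqrt\Lambda+\rho)\lesssim n\rho$. The ball in Step 2 has radius at most $2L$ and contains an uncorrupted point, so $|\mu_0-\mu|\le3L$. The final error is therefore $O(a+\sqrt{\eps b})$. Since $(\eps\sqrt\Lambda\,\rho)^{1/2}\le\eps\sqrt\Lambda+\rho$, this is $O(a+\ell^2\sqrt{\eps\Phi})$.
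\end{proof}

\appendix

\section{Concentration Bounds and Certificates}

We use three standard facts.

\begin{fact}[Gaussian Concentration and Isoperimetry~\cite{Led01}]\label{fact:gauss}
Let $G$ be a standard Gaussian matrix and $t>0$. If $f$ is $L$-Lipschitz in the Frobenius norm, then $f(G)\le\E f(G)+L\sqrt{2t}$ with probability at least $1-e^{-t}$. If a closed set has probability at least $1/2$, then $G$ is within Frobenius distance $\sqrt{2t}$ of it with probability at least $1-e^{-t}$.
\end{fact}

\begin{fact}[Matrix Deviation, {\cite[Theorem 11.1.5]{Ver18}} for an Ellipsoid]\label{fact:dev}
Let $f$ be a seminorm on $\R^n$ with $f(z)\le L|z|$, and let $g\sim\cN(0,I_n)$. Then
\[
\E\sup_{|u|\le1}\big|f(X^*u)-\sigma(u)\,\E f(g)\big|\lesssim L\sqrt{\tr\Sigma}.
\]
By Fact~\ref{fact:gauss}, the supremum is $O(L\sqrt n\,\rho)$ with probability at least $1-\beta/8$.
\end{fact}

\begin{fact}[Rudelson's Inequality~\cite{Rud99,Tro16}]\label{fact:rud}
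Let $T_i$ be independent PSD matrices of size $N\times N$. Put $\nu=\|\sum_i\E T_i\|$ and $\xi=\log(2N)\,\E\max_i\|T_i\|$. Then $\E\|\sum_i(T_i-\E T_i)\|\lesssim\sqrt{\nu\xi}+\xi$.
\end{fact}

To obtain this form, call the left side $x$. Symmetrization and the matrix Khintchine inequality give $x\lesssim\sqrt{\xi(\nu+x)}$, and one solves for $x$.

\subsection{Proof of Lemma~\ref{lem:res}}\label{app:res}

We apply Fact~\ref{fact:dev} to four seminorms, each with $L\le2/\sqrt n$. Note that $\sigma(u)/\sqrt n\le\rho|u|$.

For (R1), use $\|z\|_2$ and $|\frac1n\sum_iz_i|$. At $g$ their expectations are $1-O(n^{-1/2})$ and $O(n^{-1/2})$.

For (R2), let $f(z)^2$ be the maximum of $\frac1n\sum_ia_iz_i^2$ over the admissible $a$, and put $H=2\sqrt{\log(1/\eps)}$. Then $\E f(g)^2\le4\eps H^2+\E(g_1^2-H^2)_+\lesssim\eps\log(1/\eps)$.

For (R3), let $f(t)=\max_{z\in\mathcal Z}\frac1n\ip{z,t}$, where
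\[
\mathcal Z=\big\{z:\ \|z\|_{4/3}\le1,\ \ \|z\|_2\le2,\ \ \max_i|z_i|\le H^3\big\}.
\]
Let $h_i$ be $g_i$ clipped to $[-H,H]$, so that $3-C\eps\le\E h_1^4\le3$ and $\E h_1^6\le15$. Put
\[
\zeta=\big|\|h\|_4^4-\E h_1^4\big|+\big|\|h\|_6^6-\E h_1^6\big|,\qquad z_i=\frac{h_i^3}{3^{3/4}(1+\zeta)} .
\]
Then $\E\zeta\lesssim n^{-1/2}$ and $z\in\mathcal Z$. Since $h_i^3g_i\ge h_i^4$, we have $\frac1n\ip{z,g}\ge3^{-3/4}(\E h_1^4-4\zeta)$. Hence $\E f(g)\ge3^{1/4}-C(\eps+n^{-1/2})$, and Fact~\ref{fact:dev} gives
\[
f(t)\ge(3^{1/4}-C\eps)\,\sigma(u)-C\rho|u| .
\]
On the other hand, $t_i=(\omega_it_i-\delta_i)+\delta_i+(1-\omega_i)t_i$, so H\"older's inequality gives
\[
f(t)\le\big\|(\omega_it_i-\delta_i)_i\big\|_4+2\|\delta\|_2+\frac{H^3}{n}\sum_i(1-\omega_i)|t_i| .
\]
By Cauchy--Schwarz and (R2), the last term is $O\big(H^3\sqrt\eps\,(\sigma(u)\sqrt{\eps\log(1/\eps)}+\rho|u|)\big)$. Since $H^3\sqrt\eps\lesssim1$, comparing the two bounds proves (R3).\qed

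\subsection{Proof of Lemma~\ref{lem:cert}}\label{app:cert}

Let $g_i\in\R^m$ be the rows of $G_{[m]}$. Put $A_i=g_ig_i^\top-I$, and let $a_i\in\R^{m^2}$ be its vectorization. Then $\|\E a_ia_i^\top\|=2$ and $\E\max_i|a_i|^2\lesssim(m+\ell)^2$. We start with an isotropic bound.

\begin{lemma}\label{lem:iso}
If $m\ge\ell$, then $\E\,\Sel(G_{[m]})^2\lesssim m/n+\sqrt\eps+\sqrt{\eps m\ell}\;n^{-1/4}$.
\end{lemma}

\begin{proof}
For $m>n$ this follows from $\E\|G_{[m]}\|^2\lesssim m$, so assume $m\le n$. Put $R=\max_i|g_i|^2$ and $H=\max_{i\ne j}\ip{g_i,g_j}^2$. Standard Gaussian tail bounds show that $R$, $H$ and $\|G_{[m]}\|^2$ are $O(m)$, $O(m\ell)$ and $O(n)$ in $L^4$. We also have $A_i^2\preceq Rg_ig_i^\top+I$. Let $M$ be the symmetric block matrix with
\[
M_{ii}=0,\qquad M_{ij}=A_jA_i\quad(i\ne j).
\]

\paragraph{Reduction to $\|M\|$.}
Take a feasible $Z$, factor it as $Z_{ij}=V_iV_j^\top$, and let $S=\sum_ig_i^\top Z_{ii}g_i$. Then $\|V_0\|_F\le1$ and $\sum_{i\ge1}\|V_i\|_F^2\le k$. Since $Z_{ii}=V_iV_0^\top$,
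\[
S-k\le\sum_i\tr(A_iZ_{ii})=\Big\langle\sum_iA_iV_i,\,V_0\Big\rangle\le\Big\|\sum_iA_iV_i\Big\|_F .
\]
The square of the right side is $\sum_{i,j}\tr(A_iA_jZ_{ji})$. The terms with $i=j$ sum to at most $RS+k$. Because $Z_{ji}$ is symmetric, a term with $i\ne j$ equals $\tr(A_jA_iZ_{ji})=\tr(V_i^\top M_{ij}V_j)$. These terms therefore sum to at most $k\|M\|$. So $(S-k)_+^2\le RS+k+k\|M\|$, which gives
\begin{equation}\label{eq:toM}
n\,\Sel(G_{[m]})^2\lesssim k+R+\sqrt{k\|M\|}.
\end{equation}

\paragraph{Bounding $\|M\|$.}
For $I\subseteq[n]$, let $M^I$ retain the blocks with $i\in I$ and $j\notin I$. Averaging over uniformly random $I$ gives $M/4$, so $\E\|M\|\le4\max_I\E\|M^I\|$. Fix $I$ and condition on $(g_i)_{i\in I}$. The block columns $N_j=(A_jA_i)_{i\in I}$, $j\notin I$, are then independent, and $\|M^I\|^2=\|\sum_jN_jN_j^\top\|$.

Wick's formula gives $\E[A_jUA_j]=\tr(U)I+U^\top$ for any fixed matrix $U$. So the $(i,i')$ block of the conditional expectation of $N_jN_j^\top$ is
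\[
\ip{a_i,a_{i'}}\,I+A_{i'}A_i .
\]
The first summand contributes a matrix of norm at most $\|\sum_ia_ia_i^\top\|$. The second contributes a principal submatrix of $M$, plus diagonal blocks $A_i^2$ of norm at most $|a_i|^2\le\|\sum_ia_ia_i^\top\|$. Fact~\ref{fact:rud} gives $\E\|\sum_ia_ia_i^\top\|\lesssim n+\ell m^2$.

Next, $A_ig_j=\ip{g_i,g_j}g_i-g_j$. Using $A_j^2\preceq Rg_jg_j^\top+I$, we obtain
\[
\|N_j\|^2=\Big\|\sum_{i\in I}A_iA_j^2A_i\Big\|
\le R\big(2H\|G_{[m]}\|^2+2nR\big)+R\|G_{[m]}\|^2+n .
\]
Hence $\E\max_j\|N_j\|^2\lesssim nm^2\ell$. Apply Fact~\ref{fact:rud} conditionally to the matrices $N_jN_j^\top$ and take expectations:
\[
(\E\|M\|)^2\lesssim n\big(n+\ell m^2+\E\|M\|\big)+nm^2\ell^2 .
\]
Solving gives $\E\|M\|\lesssim n+m\ell\sqrt n$. Substituting into \eqref{eq:toM} proves the lemma.
\end{proof}

\paragraph{Proof of (C1).}
Let $m_0=\lceil\sqrt n/\ell\rceil\ge\ell$ and $m_t=2^tm_0$. Let $T=O(\ell)$ be the first index with $m_T\ge m_*$. Let $X_{\rm rest}$ be $X^*$ with its first $m_0$ columns set to zero. Split its other columns into the groups $X_t$ with indices in $(m_t,2m_t]$, for $0\le t<T$, and a last group $X_{\rm far}$.

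For $m\ge m_0$, the term $\sqrt\eps$ in Lemma~\ref{lem:iso} is dominated by the term after it. So Lemma~\ref{lem:basic}(b) gives
\[
\E\,\Sel(X_t)^2\lesssim\frac{m_t\lambda_{m_t}}n+\lambda_{m_t}\sqrt{m_t}\cdot\frac{\sqrt{\eps\ell}}{n^{1/4}}
\le\frac{m_t\lambda_{m_t}}n+\sqrt\ell\,\Phi ,
\]
where we used $m_t\lambda_{m_t}^2\le F^2$ for $m_t\le m_*$. Moreover $m_t\lambda_{m_t}\le2\sum_{m_t/2<j\le m_t}\lambda_j$, so $\sum_tm_t\lambda_{m_t}\le2\tr\Sigma$. The columns of $X_{\rm far}$ have variance at most $\lambda_{m_*}\le F/\sqrt{m_*}\le\Phi$. By Facts~\ref{fact:dev} and~\ref{fact:gauss}, $\E\,\Sel(X_{\rm far})^2\le\E\|X_{\rm far}\|^2/n\lesssim\Phi+\tr\Sigma/n$. Lemma~\ref{lem:basic}(c) and Lemma~\ref{lem:iso} now yield
\[
\E\,\Sel(X_{\rm rest})^2\lesssim\tr\Sigma/n+\ell^{3/2}\Phi,\qquad\E\,\Sel(G_{[m_0]})^2\lesssim\sqrt\eps .
\]
By Lemma~\ref{lem:basic}(a), these two seminorms are Lipschitz functions of $G$, with constants $\sqrt{\Lambda/n}$ and $1/\sqrt n$. So with probability at least $1-\beta/4$,
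\[
\Sel(X_{\rm rest})^2\lesssim\rho^2+\ell^{3/2}\Phi,\qquad\Sel(G_{[m_0]})^2\lesssim\sqrt\eps+\log(2/\beta)/n .
\]
For every projection $P$, the triangle inequality and Lemma~\ref{lem:basic}(b) give
\[
\Sel(X^*P)\le\|\Sigma^{1/2}P\|\,\Sel(G_{[m_0]})+\Sel(X_{\rm rest}).
\]
Since $\|\Sigma^{1/2}P\|^2=\|P\Sigma P\|\le\Lambda$, this proves (C1).

\paragraph{Proof of (C2).}
Let $\iota$ be the vectorization of $I$, so that $g_i\otimes g_i=a_i+\iota$. For a feasible $T$, symmetry gives $\iota^\top T\iota=\tr T\le1$ and $\iota^\top Ta_i=\ip{V,A_i}$. Here $V$ is a partial trace of $T$, so it is PSD with trace at most $1$. Hence $\Quar(G_{[m]})\le3+Y_m$, where
\[
Y_m=\Big\|\frac1n\sum_i\big(a_ia_i^\top-\E a_ia_i^\top\big)\Big\|+2\Big\|\frac1n\sum_iA_i\Big\| .
\]
For $m\le\sqrt n$, Fact~\ref{fact:rud} bounds the expectation of the first term by
\[
C\big((m+\ell)\sqrt{\ell/n}+\ell(m+\ell)^2/n\big)\lesssim\ell^2m/\sqrt n .
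\]
The second term has expectation $O(m/\sqrt n)$, even in the Frobenius norm. By Markov's inequality and a union bound, with probability at least $1/2$ we have $Y_m\lesssim\ell^3m/\sqrt n$ for all powers of two $m\le\sqrt n$. By Lemma~\ref{lem:basic}(b), $\Quar(G_{[m]})$ is nondecreasing in $m$. So the closed set of matrices that satisfy the inequalities in (C2) has probability at least $1/2$. The second part of Fact~\ref{fact:gauss} provides $G'$ with probability at least $1-\beta/4$.\qed

\section{Lower Bounds}

We prove Theorem~\ref{thm:lb}. Choose $m\le m_*$ to maximize $m\lambda_m^2$. Then
\[
F^2\le m\lambda_m^2\sum_{j\le m_*}\frac1j\lesssim\ell\,m\lambda_m^2 .
\]
Set
\[
t=\frac\eps4,\qquad L^2=\frac1{100}\sqrt{\frac mD}\;(\eps^2n)^{-1/4}.
\]
Since $m\le2\sqrt n/\eps$, we have $\eps L^2\le1/2$.

\paragraph{A one-dimensional distribution.}
Let $\alpha$ take the values $tL$, $-L$ and $2L$ with probabilities proportional to $1$, $(4t-t^3)/3$ and $(t-t^3)/6$. Direct calculation gives
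\[
\E\alpha=\E\alpha^3=0,\qquad\Pr[\alpha\ne tL]\le\eps/2,\qquad\eps L^2/4\le\varsigma:=\E\alpha^2\le\eps L^2 .
\]
Let $\nu$ be the law of $\alpha+\sqrt{1-\varsigma}\,z$, where $z\sim\cN(0,1)$ is independent of $\alpha$. Its first three moments are those of $\cN(0,1)$. So its normalized Hermite coefficients $\nu_j=\E_\nu\mathrm{He}_j/\sqrt{j!}$ vanish for $j=1,2,3$. The identity $\mathrm{He}_j(x)=\E(x+\mathrm iz)^j$ gives $\nu_j=\E(\alpha+\mathrm i\sqrt\varsigma\,z)^j/\sqrt{j!}$. For $j\ge4$ we have $\E|\alpha|^j\le\eps L^2(2L)^{j-2}$, $\varsigma^{j/2}\le\eps L^j$ and $\E|z|^j\le2^{j/2}\sqrt{j!}$. Hence
\begin{equation}\label{eq:herm}
|\nu_j|\le2\eps(4L)^j\le\eps(5L)^j .
\end{equation}

\paragraph{The planted distribution.}
Draw a uniformly random unit vector $v$ in the span of the top $m$ eigenvectors of $\Sigma$. Each sample is $\Sigma^{1/2}g$, where $g$ has law $\nu$ along $v$ and is an independent standard Gaussian on $v^\perp$. Conditioned on $\alpha=tL$, a sample has law $\cN(\mu',\Sigma')$ with
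\[
\mu'=tL\,\Sigma^{1/2}v,\qquad\Sigma'=\Sigma^{1/2}(I-\varsigma vv^\top)\Sigma^{1/2}.
\]
Thus $\frac12\Sigma\preceq\Sigma'\preceq\Sigma$, and the remaining mass is at most $\eps/2$. Since $|\Sigma^{1/2}v|^2\ge\lambda_m$,
\[
\|\Sigma'-\Sigma\|\ge\frac{\eps L^2\lambda_m}4\gtrsim\frac{\Phi}{\sqrt{D\ell}},\qquad
|\mu'|^2\ge\frac{\eps^2L^2\lambda_m}{16}\gtrsim\frac{\eps\Phi}{\sqrt{D\ell}} .
\]

\paragraph{The low-degree norm.}
A polynomial in the samples is a polynomial of no larger degree in $g_1,\dots,g_n$. Let $\mathcal L$ be the likelihood ratio of $\mathbb P_1$ to $\mathbb P_0$ in these variables, and let $\mathcal L^{\le D}$ be its projection onto polynomials of degree at most $D$. For a standard Gaussian $g$ and unit vectors $v,v'$,
\[
\E\,\mathrm{He}_j(\ip{g,v})\,\mathrm{He}_{j'}(\ip{g,v'})=\mathbf 1_{j=j'}\;j!\,\ip{v,v'}^j .
\]
So, with $v'$ an independent copy of $v$,
\[
\E_{\mathbb P_0}\big(\mathcal L^{\le D}\big)^2=\sum_{j_1+\dots+j_n\le D}\Big(\prod_i\nu_{j_i}^2\Big)\,\E\ip{v,v'}^{j_1+\dots+j_n}.
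\]
For $J\le D$ we have $0\le\E\ip{v,v'}^J\le(D/m)^{J/2}$. Put $x=25L^2\sqrt{D/m}=\frac14(\eps^2n)^{-1/4}\le\frac14$. By \eqref{eq:herm},
\[
\E_{\mathbb P_0}\big(\mathcal L^{\le D}\big)^2\le\Big(1+\eps^2\sum_{j\ge4}x^j\Big)^n\le\exp\big(\tfrac43\,n\eps^2x^4\big)=e^{1/192}\le1.01 .
\]
For a polynomial $p$ of degree at most $D$,
\[
\E_{\mathbb P_1}p-\E_{\mathbb P_0}p=\E_{\mathbb P_0}\big[(\mathcal L^{\le D}-1)(p-\E_{\mathbb P_0}p)\big].
\]
By Cauchy--Schwarz, this is at most $0.1\sqrt{\Var_{\mathbb P_0}p}$ in absolute value.\qed

\end{document}
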